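\documentclass[10pt,reqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\arabic*)}
\def\D{\mathcal D}\def\F{\mathcal F}\def\O{\mathcal O}\def\M{\mathcal M}\def\A{\mathcal A}\def\G{\mathcal G}
\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\CC{\mathbb C}\def\Gm{\mathbb G_{\mathrm m}}
\def\Sym{\operatorname{Sym}}\def\Fl{\operatorname{Fl}}\def\Fr{\operatorname{Fr}}\def\Spec{\operatorname{Spec}}
\def\eps{\varepsilon}

\title{Newton polygons of curves and Frobenius correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
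A Newton stratum of codimension $c$ in the moduli space of principally polarized abelian $g$-folds is expected to contain a family of Jacobians of dimension $3g-3-c$. We prove that, whenever this number is positive, the polygon is the Newton polygon of a smooth curve of genus $g$ in every sufficiently large characteristic, and that these curves contain a component of the expected dimension. There is no restriction on the genus, the slopes or the $p$-rank, and no congruence condition on $p$. The curves are obtained by smoothing stable curves with superspecial components. To leading order, the Newton conditions on such a smoothing ask for a point on the intersection of the graph of Frobenius with a correspondence on a flag variety. We show that this correspondence is dominant over both factors, so that Hrushovski's twisted Lang--Weil theorem supplies the point.
\end{abstract}

\tableofcontents

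\section{Introduction}

The Newton polygon of an abelian variety in characteristic $p$ records the isogeny class of its $p$-divisible group. For principally polarized abelian varieties the resulting stratification of $\A_g$ is well understood: every symmetric polygon $\xi$ occurs, and the codimension $c(\xi)$ of its stratum is a count of lattice points \cite{O00,O01}. Which polygons occur for Jacobians of \emph{smooth} curves is a long-standing question (cf.\ \cite[\S8.5]{O05} and the survey \cite{PrSurvey}). Comparing $c(\xi)$ with $\dim\M_g=3g-3$ divides it in two. For $c(\xi)>3g-3$, a curve with polygon $\xi$ is an unlikely intersection. For smaller $c(\xi)$ one expects such curves to exist, and the problem is to produce them.

The difficulty is that singular curves, whose Jacobians decompose, meet the Newton strata in families of excessive dimension. Pries \cite{Pr} realizes a polygon whenever these families can be shown to be too small to fill the intersection, and obtains all polygons of $p$-rank at least $g-4$. Every $p$-rank occurs by \cite{FvdG}. Supersingular curves exist in every characteristic in genus four \cite{KHS}; after partial results in \cite{BP}, Ray has recently settled genus five and six (see the account in \cite{Ku}). Further polygons are known from curves with automorphisms, for special $p$ or under congruence conditions on $p$ (cf.\ \cite{GV,LMPT}).

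The purpose of this work is to solve the existence problem, in large characteristic, for all polygons of positive expected dimension.

\subsection{Notation}

Throughout, $p$ is an odd prime and $k=\overline{\mathbb F}_p$. A \emph{Newton polygon of genus $g$} is a convex piecewise linear function $\xi:[0,2g]\to\mathbb R$ with $\xi(0)=0$, with slopes in $[0,1]$ and integral break points, such that $\xi(2g-x)=\xi(x)+g-x$. Its $p$-rank is the multiplicity of the slope $0$, and
\[
c(\xi)=\sum_{x=1}^g\lceil\xi(x)\rceil .
\]
We write $\M_g[\ge\xi]\subset\M_{g,k}$ for the closed locus of smooth curves whose polygon lies on or above $\xi$. The space of symmetric $m\times m$ matrices is denoted by $\Sym_m$. For $\tau\in\Sym_m$ we put $\tau(y,y')=y^t\tau y'$, and we let $\tau'$ be the matrix obtained by deleting the first row and column.

\subsection{The main result}

\begin{thm}\label{thm:main}
Let $\xi$ be a Newton polygon of genus $g\ge2$ with $c(\xi)\le 3g-4$. Then, for all sufficiently large primes $p$, there is a smooth projective curve of genus $g$ over $\overline{\mathbb F}_p$ with Newton polygon $\xi$. More precisely, $\M_g[\ge\xi]$ has an irreducible component of dimension $3g-3-c(\xi)$ whose generic Newton polygon is $\xi$.
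\end{thm}

For example, the polygon with slopes $h/g$ and $1-h/g$ has $c\le(h+1)(g+1)/2-1$, and the polygon with $p$-rank $g-m$ and remaining slopes $1/2$ has $c=\lfloor(m+1)^2/4\rfloor$.

\begin{cor}
For $p$ sufficiently large in terms of $g$, there are smooth curves of genus $g$
\begin{enumerate}
\item with slopes $h/g$ and $1-h/g$, for every $g\ge11$ and $1\le h\le4$;
\item with $p$-rank $g-m$ and remaining slopes $1/2$, for every $m\le g$ with $\lfloor(m+1)^2/4\rfloor\le3g-4$.
\end{enumerate}
\end{cor}

\begin{rem}
We do not make the bound on $p$ explicit. The method does not reach the borderline $c(\xi)=3g-3$, where the expected solutions are isolated and so cannot approach the boundary of $\M_g$.
\end{rem}

\subsection{The method in outline}

Let $f$ be the $p$-rank of $\xi$, put $m=g-f$, and let $\zeta$ be the polygon of genus $m$ obtained by discarding the slopes $0$ and $1$. The proof has three components.

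\begin{enumerate}[label=(\Alph*)]
\item \emph{Leading terms} (\S\ref{sec:newton}). The deformations of a superspecial abelian $m$-fold are parameterized by a symmetric matrix $t$. For $t=\eps\tau$ with $\tau$ of corank one, the stratum of $\zeta$ is cut out by $c(\zeta)$ equations. At $\eps=0$, they say that a certain flag is partially isotropic for $\tau$ and is carried to itself by $\tau$ followed by Frobenius.
\item \emph{A correspondence} (\S\ref{sec:flags}). As $\tau$ runs through a cone $K\subset\Sym_m$, the pairs consisting of such an isotropic flag and its image under $\tau$ form a correspondence defined over $\QQ$. It dominates both factors if $K$ contains few matrices of low rank.
\item \emph{Cones from stable curves} (\S\ref{sec:curves}). Gluing superspecial curves of genus at most three along a graph, we obtain cones $K$ of first-order periods in which all moduli of the stable curve are visible. Suitable graphs give band matrices, whose rank loci are easy to bound.
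\end{enumerate}

\subsection{A first example}

Let $g=10$ and let $\xi$ have slopes $2/5$ and $3/5$. The lattice points below $\xi$ form rows of lengths $\beta=(10,8,5,3)$, so $c(\xi)=26=3g-4$. We use a chain of superspecial curves of genera $1,2,2,2,2,1$. Its cone consists of the block tridiagonal symmetric matrices whose three off-diagonal $2\times2$ blocks have rank at most one. Counting parameters along successive diagonals gives $\lambda=(10,9,5,3)$. The condition needed in (B) is that, from the second one on, the partial sums of $\lambda$ exceed those of $\beta$. Here this reads $19>18$, $24>23$, $27>26$, and we obtain a one-dimensional family of smooth curves with polygon $\xi$.

\section{Newton strata near a superspecial point}\label{sec:newton}

In this section and the next, $\zeta$ is a Newton polygon of genus $m\ge2$ and $p$-rank zero. For $b\ge0$ put
\[
\beta_b=\#\{x\in\{1,\dots,m\}:\zeta(x)>b\},\qquad D=\{(a,b): b\ge0,\ b\le a<b+\beta_b\}.
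\]
We let a pair $(a,b)$ with $a\ge b\ge0$ stand for the lattice point $(m-a+b,b)$. Then $D$ consists of the points below $\zeta$, and $|D|=c(\zeta)$. The \emph{corners} are the pairs that stand for the origin or for a break point of $\zeta$ with abscissa at most $m$.

The slopes of $\zeta$ on $[0,m]$ lie in $(0,1/2]$. Hence
\begin{equation}\label{eq:rows}
\beta_0=m,\qquad \beta_{b+1}\le\beta_b-2\quad\text{whenever }\beta_{b+1}>0 .
\end{equation}
In particular, the union $\widetilde D$ of $D$ and its mirror image is closed under decreasing either coordinate. The same holds after adjoining a corner and its mirror image. Every corner other than $(m,0)$ satisfies $1\le b\le a\le m-1$.

\subsection{The universal deformation}

All principally polarized superspecial abelian $m$-folds over $k$ have the same quasi-polarized $p$-divisible group \cite[\S6.1]{LO}. Its Dieudonn\'e module has a symplectic basis $e_i,f_i$ with $Fe_i=f_i=-Ve_i$. By the theory of displays (\cite{NO}, \cite[\S1]{O00}), its universal deformation in characteristic $p$ lives over $k[[t_{ij}]]$, where $t=(t_{ij})$ is symmetric, and has the following properties.

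\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} At a geometric point $k[[t_{ij}]]\to k'$, the Dieudonn\'e module has basis $e_i,Ve_i$, and
\[
(F+V)e_j=\sum_i[t_{ij}]e_i,
\]
where brackets denote Teichm\"uller lifts.
\item\label{D2} For $m=m_1+m_2$, the product of two deformations corresponds to the block diagonal sum of their matrices. To first order, $t$ gives the usual identification of the tangent space with the symmetric tensors on the Lie algebra.
\end{enumerate}

\subsection{A Schur complement}

The following is a power series variant of Oort's Cayley--Hamilton method \cite{O00}. Let $k'\supset k$ be algebraically closed, let $W=W(k')$ with Frobenius $\sigma$, and let $L=W[1/p]$. The \emph{digits} of $\sum p^b[w_b]\in W$ are the elements $w_b$. Let $\D=L[F^{\pm1}]$ be the skew Laurent ring with $Fw=w^\sigma F$, and put $V=pF^{-1}$. For a rational number $0<s<1$, let $\D_s$ be the completion of $\D$ for the valuation
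\[
v_s\Big(\sum P_dF^d\Big)=\min_d\,(v_p(P_d)+sd).
\]

\begin{lem}\label{lem:slopes}
For $0\ne P\in\D_s$, the dimension of $\D_s/\D_sP$ over $L$ is the horizontal length of the side of slope $s$ of the lower convex hull of the points $(m-d,v_p(P_d))$. For an isocrystal $H$, the dimension of $\D_s\otimes_\D H$ is the multiplicity of the slope $s$ in $H$.
\end{lem}
\begin{proof}
Let $d_-\le d_+$ be the extreme exponents at which $v_s(P)$ is attained. The associated graded ring of $\D_s$ is a skew Laurent ring in $F$ over $k'[p^{\pm1}]$, and the extreme coefficients of the initial form of $P$ are units. Division by this form therefore has a unique remainder supported in $d_-\le d<d_+$. Since $v_s$ is discrete and $\D_s$ is complete, the same is true for division by $P$. The second statement follows by applying the first to the summands $\D/\D(F^r-p^q)$ in the Dieudonn\'e--Manin decomposition.
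\end{proof}

Let $T$ be a symmetric matrix over a commutative ring, with $T'$ invertible. With $\mathbf e$ the first standard vector, put
\begin{equation}\label{eq:Gv}
G=\begin{pmatrix}0&0\\0&T'^{-1}\end{pmatrix},\qquad v=\mathbf e-GT\mathbf e,\qquad \delta=v^tTv=\det T/\det T' .
\end{equation}
If $T$ has entries in $W$, the series
\begin{equation}\label{eq:Sigma}
\Sigma=-\delta+\sum_{n\ge0}v^t(F+V)\big(G(F+V)\big)^nv=\sum_{d\in\ZZ}\Sigma_dF^d
\end{equation}
converges in every $\D_s$, and its coefficients $\Sigma_d$ lie in $W$.

\begin{prop}\label{prop:schur}
In the situation of \ref{D1}, assume that $T=([t_{ij}])$ has $T'$ invertible over $W$. Let $\nu$ be the Newton polygon of the Dieudonn\'e module, and let $\Sigma_{ab}$ be the $b$-th digit of $\Sigma_{a-b}$.
\begin{enumerate}
\item If $\nu\ge\zeta$, then $\Sigma_{ab}=0$ for all $(a,b)\in D$.
\item If $\Sigma_{ab}$ vanishes for all $(a,b)\in D$ and for no corner, then $\nu=\zeta$.
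\end{enumerate}
\end{prop}
\begin{proof}
The left $\D$-module with relation matrix $F+V-T$ is spanned over $L$ by the $e_i$ and $Ve_i$, so it is the isocrystal $H$ in question. Since $v_s(F)$ and $v_s(V)$ are positive, the block $F+V-T'$ is invertible over $\D_s$ by a geometric series. Multiply the relation matrix on the right by the identity matrix with its first column replaced by $v$, and on the left by the transpose of that matrix. This turns $T$ into the block sum of $\delta$ and $T'$. Eliminating the invertible block leaves the Schur complement \eqref{eq:Sigma}. Thus $\D_s\otimes H\cong\D_s/\D_s\Sigma$. By Lemma \ref{lem:slopes}, the slopes of $\nu$ in $(0,1)$, with multiplicities, are those of the lower hull of the points $(x,v_p(\Sigma_{m-x}))$.

The anti-automorphism of $\D$ which fixes $L$ and exchanges $F$ and $V$ preserves each summand of \eqref{eq:Sigma}. Hence $v_p(\Sigma_{-d})=v_p(\Sigma_d)+d$. So our set of points is invariant under $(x,y)\mapsto(2m-x,y+m-x)$, and it lies in $y\ge0$.

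If $\nu\ge\zeta$, all $2m$ slopes lie in $(0,1)$. By symmetry, the corresponding sides extend from $x=0$ to $x=2m$. They start at height at least $0$, so $v_p(\Sigma_{m-x})\ge\nu(x)\ge\zeta(x)$, which is (1). Under the hypothesis of (2), the points with $0\le x\le 2m$ lie on or above $\zeta$ and include its end points and break points. The points with $x<0$ or $x>2m$ then do not affect the sides with slope in $(0,1)$, and $\nu=\zeta$.
\end{proof}

\subsection{Leading terms}

Let $\tau\in\Sym_m(k')$ have $\tau'$ invertible, and define $G$ and $v$ by \eqref{eq:Gv}. Writing $y^{(1/p)}$ for the entrywise $p$-th root, we set
\[
y_0=v,\qquad y_{j+1}=G\,y_j^{(1/p)},\qquad \bar h_{00}=\det\tau,\qquad \bar h_{ab}=y_b^t\,y_{a-1}^{(1/p)}\quad(a\ge1).
\]
A suitable $p$-power of each $\bar h_{ab}$ is a regular function of $\tau$.

\begin{prop}\label{prop:leading}
Let $\O$ be a $k$-algebra which is a domain, let $\eps\in\O$, and let $\tau\in\Sym_m(\O)$ have $\tau'$ invertible. For $a\ge b\ge 0$ there are elements $h_{ab}\in\O$ such that, at every geometric point of $\Spec\O$,
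\begin{enumerate}
\item if $\eps\ne0$, then $h_{ab}$ vanishes if and only if $\Sigma_{ab}$, formed with $t=\eps\tau$, vanishes;
\item if $\eps=0$, then $h_{ab}$ vanishes if and only if $\bar h_{ab}(\tau)$ vanishes.
\end{enumerate}
\end{prop}
\begin{proof}
Take $h_{00}=\det\tau$, and assume $a\ge1$. It suffices to find $h_{ab}$ in the perfection $\O^{\rm perf}$. Form $\tilde G,\tilde v,\tilde\delta$ from the matrix $([\tau_{ij}])$ over $W(\O^{\rm perf})$. Where $\eps\ne0$, the corresponding quantities for $t=\eps\tau$ are $[\eps]^{-1}\tilde G$, $\tilde v$ and $[\eps]\tilde\delta$.

Expand \eqref{eq:Sigma} as a sum over words $\omega$ in $F$ and $V$. If $\omega$ has length $n\ge1$, let $b(\omega)$ be its number of letters $V$, and let $\ell_i$ be the number of letters $F$ minus the number of letters $V$ among the first $i$. The term of $\omega$ is $p^{b(\omega)}[\eps]^{-o(\omega)}C(\omega)F^{\ell_n}$, where
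\[
C(\omega)=\tilde v^t\,\tilde G^{\sigma^{\ell_1}}\cdots\tilde G^{\sigma^{\ell_{n-1}}}\,\tilde v^{\sigma^{\ell_n}},\qquad o(\omega)=\sum_{0<i<n}p^{\ell_i}.
\]
The term $-\delta$ belongs to the empty word, with $C=-\tilde\delta$ and $o=-1$.

Only the finitely many words with $\ell_n=a-b$ and $b(\omega)\le b$ contribute to $\Sigma_{a-b}$ modulo $p^{b+1}$. Among them, $\omega_0=F^aV^b$ is the unique one with maximal $o$. Indeed, $o$ increases when a factor $VF$ is replaced by $FV$, and when $F^iV^j$ is replaced by $F^{i+1}V^{j+1}$. Summing over these words, we may therefore define
\[
H_{ab}=\sum_\omega p^{b(\omega)}\big[\eps^{o(\omega_0)-o(\omega)}\big]C(\omega)\in W(\O^{\rm perf}),
\]
and we let $h_{ab}$ be its $b$-th digit. Where $\eps\ne0$, we have $h_{ab}=\eps^{o(\omega_0)}\Sigma_{ab}$. Where $\eps=0$, the element $h_{ab}$ is the reduction of $C(\omega_0)$ modulo $p$. Applying $\sigma^{-a}$ to this reduction gives
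\[
\big(G^{\sigma^{-1}}\cdots G^{\sigma^{1-a}}v^{\sigma^{-a}}\big)^t\big(G\,G^{\sigma^{-1}}\cdots G^{\sigma^{1-b}}v^{\sigma^{-b}}\big)=\bar h_{ab}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:flag}
We have $\bar h_{a0}(\tau)=0$ for all $0\le a<m$ if and only if there is a complete flag $\F$ in $k'^m$ with
\begin{equation}\label{eq:frob}
\F_1=\ker\tau,\qquad \F_i=(\tau\F_{i+1})^{(p)}\quad(1\le i<m).
\end{equation}
In this case $\F_i=\langle y_0,\dots,y_{i-1}\rangle$, we have $\bar h_{ab}=\tau(y_a,y_b)$ for $b\le a<m$, and $\bar h_{m0}\ne0$.
\end{lem}
\begin{proof}
Either condition implies that $\ker\tau=\langle v\rangle$, so that the image of $\tau$ is $v^\perp$. Moreover, $\tau Gw=w-(v^tw)\mathbf e$ for every vector $w$. Hence, for $a\ge1$, the equation $\bar h_{a0}=0$ is equivalent to $\tau y_a=y_{a-1}^{(1/p)}$.

If these equations hold for $a<m$, then $y_{m-1},\dots,y_0,0$ is an orbit of the semilinear map $y\mapsto(\tau y)^{(p)}$. So $y_0,\dots,y_{m-1}$ is a basis, and its flag satisfies \eqref{eq:frob}. Conversely, assume \eqref{eq:frob} and suppose inductively that $y_{a-1}\in\F_a\setminus\F_{a-1}$, where $a<m$. Then $y_{a-1}^{(1/p)}\in\tau\F_{a+1}$, so $\bar h_{a0}=0$ and $y_a\in\F_{a+1}\setminus\F_a$. The formula for $\bar h_{ab}$ follows. Finally, $v$ is not orthogonal to the whole basis $y_j^{(1/p)}$, so $\bar h_{m0}\neq0$.
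\end{proof}

\section{Cones of quadratic forms and isotropic flags}\label{sec:flags}

We now remove Frobenius from the conditions of Lemma \ref{lem:flag} and study what remains in characteristic zero.

\subsection{Profiles}

\begin{defi}\label{def:cone}
A closed, geometrically irreducible subvariety $K\subset\Sym_m$ over $\QQ$ is a \emph{connected cone} if
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} it is stable under adding diagonal matrices and under $\tau\mapsto U\tau U$ for diagonal $U$;
\item\label{K2} it contains a real matrix whose off-diagonal entries are non-negative and whose non-zero off-diagonal entries form a connected graph on $\{1,\dots,m\}$.
\end{enumerate}
Let $K_{\le r}$ be the locus of rank at most $r$. A \emph{profile} of $K$ is a sequence of non-negative integers $\lambda_0=m$, $\lambda_1=m-1$, $\lambda_2,\dots$ with sum $\dim K$, such that
\begin{equation}\label{eq:profile}
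\dim K_{\le r}\le\sum_i\min(\lambda_i,r)\qquad\text{for all }r\ge0 .
\end{equation}
We call $K$ \emph{adapted to $\zeta$} if it has a profile with
\begin{equation}\label{eq:adapted}
\beta_0+\dots+\beta_{j-1}<\lambda_0+\dots+\lambda_{j-1}\qquad\text{for all }j\ge2 .
\end{equation}
\end{defi}

We are interested in the equations
\begin{equation}\label{eq:iso}
\tau(y_a,y_b)=0\qquad\text{for all }(a,b)\in D
\end{equation}
on a matrix $\tau$ and a basis $y_0,\dots,y_{m-1}$. By the closure properties of $\widetilde D$, they depend only on the flag of the basis. When they hold, the vanishing of $\tau(y_a,y_b)$ at a corner with $b\ge1$ also depends only on the flag. The next proof is an instance of the positive matching argument of \cite{CW}.

\begin{lem}\label{lem:codim}
If $\tau\in\Sym_m(\CC)$ has rank $r$, then the solutions of \eqref{eq:iso} have codimension at least $\sum_b\min(\beta_b,r)$ in the space of bases.
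\end{lem}
\begin{proof}
Along row $b$ of $D$, the sum $a+b$ runs through the interval $I_b=[2b,2b+\beta_b-1]$. By \eqref{eq:rows} these intervals are nested. So there is a set $I$ of $r$ integers with $|I\cap I_b|=\min(\beta_b,r)$ for all $b$. In suitable linear coordinates, $\tau(y_a,y_b)=\sum_{i\in I}x_{ai}x_{bi}$.

Give $x_{ai}$ the weight $-(2a-i)^2$. Then $x_{ai}x_{bi}$ has weight $-2(a+b-i)^2-2(a-b)^2$. For $a+b\in I$, the leading term of $\tau(y_a,y_b)$ is therefore $x_{a,a+b}\,x_{b,a+b}$. These monomials are pairwise coprime, so the corresponding equations form a regular sequence.
\end{proof}

\subsection{The correspondence}

Let $\Fl$ be the variety of complete flags in $m$-space. Let $\Gamma\subset K\times\Fl$ be the locally closed subscheme of pairs $(\tau,\F)$ satisfying \eqref{eq:iso}, such that $\tau$ has rank $m-1$ and $\F_1$ is spanned by a vector with no zero coordinate. On $\Gamma$ we have $\F_1=\ker\tau$, and $\tau'$ is invertible. We define
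\[
\pi_1,\pi_2:\Gamma\to\Fl,\qquad \pi_1(\tau,\F)=\F,\qquad \pi_2(\tau,\F)=(\tau\F_2\subset\dots\subset\tau\F_m).
\]
Then \eqref{eq:frob} becomes $\pi_1=\Fr_p\circ\,\pi_2$. By \ref{K1}, we have $K=K_0\times\mathbb A^m$, where $K_0$ consists of the matrices in $K$ with zero diagonal.

\begin{prop}\label{prop:corr}
Let $K$ be a connected cone adapted to $\zeta$, and put $e=\dim K-c(\zeta)$.
\begin{enumerate}
\item $\Gamma$ is geometrically irreducible and reduced, has dimension $\dim\Fl+e$, and dominates $K_0$. At its generic point, $\tau(y_a,y_b)\neq0$ for every corner with $b\ge1$.
\item Both $\pi_1$ and $\pi_2$ are dominant.
\end{enumerate}
\end{prop}
\begin{proof}
We work over $\CC$. For (1), we replace flags by bases, which gives a torsor $\widetilde\Gamma\to\Gamma$ under the group of triangular matrices. The equations \eqref{eq:iso} with $b=0$ say that $\tau y_0=0$. They determine the diagonal of $\tau$ from its off-diagonal part and from $y_0$. Thus $\det\tau'$ becomes a function on $K_0\times\Gm^m$.

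We claim that this function is not a square in the function field. Rescaling by $y_0$ as in \ref{K1}, we may assume $y_0=(1,\dots,1)$. By the matrix-tree theorem, $\pm\det\tau'$ is then the sum, over all spanning trees on $\{1,\dots,m\}$, of the products of the corresponding entries. Choose a vertex $i$ whose removal does not disconnect the graph in \ref{K2}, and multiply the entries $\tau_{ij}$, $j\neq i$, by a variable $u$. The tree sum vanishes at $u=0$, and its coefficient of $u$ is positive at the matrix in \ref{K2}. So it vanishes to order exactly one, which proves the claim.

For $a\ge1$, write $y_a$ as a multiple of $y_0$ plus a vector $(0,y'_a)$, and let $Y\in GL_{m-1}$ have columns $y_a'$. The remaining equations say that $Q=Y^t\tau'Y$ lies in the linear space $\Lambda$ of symmetric matrices, indexed by $1,\dots,m-1$, which vanish on $\widetilde D$. By \eqref{eq:rows}, we have $a+b<m$ on $D$, so $\Lambda$ contains invertible antidiagonal matrices. Consider the variety
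\[
\big\{(\tau,y_0,Q,d)\ :\ \tau y_0=0,\ Q\in\Lambda,\ d^2\det\tau'=\det Q\ne0\big\}.
\]
It is an \'etale double cover of an open subset of $K_0\times\Gm^m\times\Lambda$, and it is irreducible by the claim. Via $d=\det Y$, the scheme $\widetilde\Gamma$ maps smoothly onto it, with fibres $SO_{m-1}\times\mathbb A^{m-1}$. Hence $\widetilde\Gamma$ is integral of dimension $\dim K+m^2-|D|$ and dominates $K_0$ and $\Lambda$. Since the corners lie outside $D$, this proves (1).

For $\pi_1$, fix a general basis. The solutions $\tau\in K$ of \eqref{eq:iso} form a cone of dimension at least $e$, and all of them are singular. By Lemma \ref{lem:codim} and \eqref{eq:profile}, those of rank $r$ form a set of dimension at most
\[
\sum_i\min(\lambda_i,r)-\sum_b\min(\beta_b,r)=e-\sum_i(\lambda_i-r)^++\sum_b(\beta_b-r)^+ .
\]
For $r\le m-2$ this is less than $e$. Indeed, let $j$ be the number of rows with $\beta_b>r$. If $j\ge2$, use \eqref{eq:adapted}; if $j=1$, use $\lambda_0=\beta_0$ and $\lambda_1>r$. So there is a solution of rank $m-1$, and $\pi_1$ is dominant.

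At a general point of $\Gamma$, the kernel of $d\pi_1$ therefore has dimension $e$. It is the space
\[
Z=\{\dot\tau\in T_\tau K:\ \dot\tau(y_a,y_b)=0\text{ for }(a,b)\in D\}.
\]
Let $(\dot\tau,\dot y)$ represent a tangent vector killed by $d\pi_2$. Then $\dot\tau y_a+\tau\dot y_a\in\tau\F_{a+1}$ for all $a$. Pairing with $y_b$ gives $\dot\tau(y_a,y_b)+\tau(\dot y_a,y_b)=0$ for $(a,b)\in\widetilde D$. Add this to the same equation for $(b,a)$, and subtract the linearization of \eqref{eq:iso}. The result is $\dot\tau\in Z$. If $\dot\tau=0$, then $\dot y_a\in\F_{a+1}$ for all $a$, because $\ker\tau=\F_1$; so the tangent vector is zero. Thus $\ker d\pi_2$ has dimension at most $e$, and $\pi_2$ is dominant.
\end{proof}

\section{Smoothing curves with superspecial components}\label{sec:curves}

\subsection{Graphs and their cones}

\begin{defi}
A \emph{gluing graph} $\G$ is a finite connected graph without loops whose vertices $v$ carry genera $g_v\in\{1,2,3\}$, subject to the following rule. Adjacent vertices have genera $(1,2)$, $(2,2)$, $(2,3)$ or $(3,3)$, and they are then joined by exactly $1$, $1$, $2$ or $3$ edges, respectively. Vertices of genus $1$ are leaves.

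Put $m=\sum g_v$. The cone $K(\G)\subset\Sym_m$ consists of the matrices, divided into blocks $\tau_{vw}$ of size $g_v\times g_w$, such that $\tau_{vw}=0$ for distinct non-adjacent vertices, and $\tau_{vw}$ has rank at most one for adjacent vertices of genus $2$.
\end{defi}

This is a connected cone: for \ref{K2}, set all permitted entries equal to $1$. Counting the diagonal entry of a leaf together with its edge, each edge contributes $3$ parameters and each vertex $3g_v-3$. Hence
\begin{equation}\label{eq:dimK}
\dim K(\G)=3m-3+3b_1(\G),
\end{equation}
where $b_1$ is the first Betti number.

\begin{prop}\label{prop:graph}
Let $\zeta$ have genus $m\ge3$ and $p$-rank zero, and let $f'\ge0$ be minimal with $c(\zeta)<3m-3+3f'$. Then there is a gluing graph $\G$ with $\sum g_v=m$ and $b_1(\G)=f'$ such that $K(\G)$ is adapted to $\zeta$.
\end{prop}

The proof is elementary and is given in Appendix \ref{app}.

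\subsection{First-order periods}

Fix a gluing graph $\G$ with $m\ge3$ and an integer $f\ge b_1(\G)$. Put $g=m+f$ and $K=K(\G)$. We add $f-b_1(\G)$ loops at a vertex of genus at least $2$.

Over an algebraically closed field, choose for each vertex a smooth curve $C_v$ of genus $g_v$ with a basis of $H^0(C_v,\Omega)$. We require $C_v$ to be non-hyperelliptic if $g_v=3$. Let $S$ be the smooth variety of dimension $3g-3$ which parameterizes
\begin{itemize}
\item a matrix $d_v\in\Sym_{g_v}$ for each vertex;
\item for each edge or loop $\alpha$ from $v$ to $w$, points $P_\alpha\in C_v$ and $Q_\alpha\in C_w$, where all these points are distinct, and the point on a curve of genus $1$ is a fixed origin;
\item for each $\alpha$, a non-zero vector $u_\alpha\in T_{P_\alpha}C_v\otimes T_{Q_\alpha}C_w$.
\end{itemize}
Evaluating differentials on $u_\alpha$ gives a $g_v\times g_w$ matrix of rank one. We define $\rho:S\to K$ by letting the diagonal blocks be the $d_v$ and, for $v\ne w$, letting the block $(v,w)$ be the sum of these matrices over the edges from $v$ to $w$.

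\begin{lem}\label{lem:secant}
In characteristic zero, $\rho$ is smooth at some point of $S$, for every choice of the $C_v$.
\end{lem}
\begin{proof}
It suffices to check for each off-diagonal block that the differential is surjective at a general point. We identify points with vectors representing their canonical images. An edge with end points $P,Q$ contributes the span of $P\otimes Q$, $P'\otimes Q$ and $P\otimes Q'$, where $P'$ and $Q'$ are further points of the tangent lines. The canonical map in genus $2$ is onto $\mathbb P^1$, which settles the types $(1,2)$ and $(2,2)$.

For type $(2,3)$, let $P_1,P_2$ be the points on the quartic. The span contains all tensors $P_i\otimes Q$. Modulo these, it contains $P_1'\otimes Q_1$ and $P_2'\otimes Q_2$, which are independent for general points.

For type $(3,3)$, take the $P_i$ and the $Q_i$ as bases, and write $P_i'=\sum_{j\ne i}a_{ij}P_j$ and $Q_i'=\sum_{j\ne i}b_{ij}Q_j$. The determinant of the nine tensors is
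\[
\pm a_{12}a_{23}a_{31}\,b_{12}b_{23}b_{31}\pm a_{13}a_{21}a_{32}\,b_{13}b_{21}b_{32}.
\]
Choose $P_1$ general, let $P_2$ be another point of the quartic on the tangent line at $P_1$, and choose the other points generally. Then $a_{13}=0$. The first product is non-zero, because a general tangent line is not a bitangent.
\end{proof}

Now let the $C_v$ be superspecial curves over $k$. We identify the $p$-divisible groups of their Jacobians with those of \S\ref{sec:newton}, and use the resulting bases of differentials.

\begin{prop}\label{prop:periods}
Let $p$ be sufficiently large, let $x\in S(k)$, and put $\O=\widehat\O_{S,x}[[\eps]]$. There are a flat morphism $\Spec\O[1/\eps]\to\M_{g,k}$ and a matrix $\tau\in\Sym_m(\O)$ with $\tau\equiv\rho$ modulo $\eps$, with the following property. At every geometric point of $\Spec\O[1/\eps]$, the slopes of the curve are $0$ and $1$, each taken $f$ times, together with those of the module \ref{D1} for $t=\eps\tau$.
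\end{prop}
\begin{proof}
Glue the $C_v$ at the points prescribed by $x$. This gives a stable curve of genus $g$. Let $R$ be its universal deformation ring over $k$, with smoothing parameters $q_\alpha$. The generalized Jacobian over $R$ has a Raynaud extension with toric part of rank $f$ and principally polarized abelian part $A$. Where the curve is smooth, the $p$-divisible group of its Jacobian has a filtration with quotients $\mu_{p^\infty}^f$, $A[p^\infty]$ and $(\QQ_p/\ZZ_p)^f$ \cite[III.7]{FC}. Since $A$ deforms $\prod\operatorname{Jac}(C_v)$, it is described by a matrix $t\in\Sym_m(R)$.

Modulo all $q_\alpha$, the scheme $A$ is the product of the Jacobians of the components, so $t$ is block diagonal by \ref{D2}. The Torelli map is \'etale at each $C_v$. Therefore the entries of the diagonal blocks $t_{vv}$, the $q_\alpha$, and local coordinates for the points $P_\alpha,Q_\alpha$ form a coordinate system on $R$. Let $I$ be the ideal generated by the first two kinds of coordinates.

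We determine the coefficient of $q_\alpha$ in the off-diagonal blocks modulo $I$. For this, we may set the other smoothing parameters equal to zero and normalize the corresponding nodes, which does not change $A$. If $\alpha$ is a loop, $t$ remains block diagonal. If $\alpha$ joins $v\ne w$, only the block $t_{vw}$ and its transpose appear, and they come from the smoothing of the compact type curve $C_v\cup C_w$. By the classical variational formula \cite[Corollary 3.2]{Fay}, the differential of the Torelli map sends the normal line to the boundary at this curve isomorphically onto the line spanned by $P_\alpha\otimes Q_\alpha$, inside the normal space $H^0(C_v,\Omega)^*\otimes H^0(C_w,\Omega)^*$ to the locus of products. This is an algebraic statement on a moduli stack of finite type over $\ZZ$, so it persists for large $p$. After rescaling the $q_\alpha$ by units and trivializing the tangent lines, we obtain
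\[
t_{vw}\equiv\sum_{\alpha:\,v\to w}q_\alpha\,P_\alpha\otimes Q_\alpha\pmod{I^2}.
\]

Define $R\to\O$ by $t_{vv}\mapsto\eps d_v$ and $q_\alpha\mapsto\eps u_\alpha$, keeping the remaining coordinates. Then $t=\eps\tau$ with $\tau\equiv\rho$. The $u_\alpha$ are units, so the curve is smooth over $\O[1/\eps]$. On polynomial rings, our substitution is smooth after inverting $\eps$, and $\O$ is a completion of its base change to $R$. Hence $\O[1/\eps]$ is flat over $R$, and thus over $\M_{g,k}$.
\end{proof}

The required components exist for $p\ge5$. In genus $1$ this is classical, and in genus $2$ it is \cite[Proposition 3.1]{IKO}. In genus $3$ we use the quartics
\[
x^4+y^4+z^4=(a+1)(x^2y^2+y^2z^2+z^2x^2)
\]
of \cite{AT}, which are smooth for $a\notin\{-3,0,1\}$. Their differentials are spanned by pullbacks from the quotients by the three sign changes, and each quotient is the Legendre curve with parameter $a$. There are $(p-1)/2$ supersingular parameters, so one of them differs from $-3$. For this value the Cartier operator vanishes, and the quartic is superspecial.

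\subsection{Application: Existence of smooth curves}

The last ingredient is the following form of the twisted Lang--Weil theorem.

\begin{thm}[Hrushovski \cite{Hr}]\label{thm:hr}
Let $\pi_1,\pi_2:\Gamma\to X$ be morphisms of schemes of finite type over $\ZZ$. Assume that the generic fibres are geometrically irreducible varieties, on which both morphisms are dominant. Let $B$ be of finite type over $\ZZ$, and let $U\subset\Gamma\times B$ be open, with non-empty fibre over every point of $B_\QQ$. Then, for all sufficiently large $p$ and all $b\in B(\overline{\mathbb F}_p)$, there is a point $\gamma\in U_b(\overline{\mathbb F}_p)$ with $\pi_1(\gamma)=\Fr_p(\pi_2(\gamma))$.
\end{thm}

With $\Fr_p$ replaced by a field automorphism, the conclusion is a first-order sentence which holds in every existentially closed difference field of characteristic zero. By \cite{Hr}, such sentences hold in $(\overline{\mathbb F}_p,\Fr_p)$ for large $p$.

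\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f$, $m$ and $\zeta$ be as in the introduction, and put $c=c(\xi)=c(\zeta)$. If $m\le2$, then $\xi$ is determined by its $p$-rank, and the assertion is \cite[Theorem 2.3]{FvdG}. Assume $m\ge3$. Since $c<3m-3+3f$, Proposition \ref{prop:graph} gives a gluing graph $\G$ with $b_1(\G)\le f$ whose cone $K$ is adapted to $\zeta$.

By Proposition \ref{prop:corr}, there is a dense open subset $\Gamma^\circ\subset\Gamma$ on which $\pi_1$ is smooth of relative dimension $e=\dim K-c$, and on which $\tau(y_a,y_b)\ne0$ for all corners with $b\ge1$. We spread this out over $\ZZ$, after inverting finitely many primes.

Let $B$ be a scheme of finite type parameterizing, by their equations, all choices of the curves $C_v$ with bases of differentials. Let $U\subset\Gamma^\circ\times B$ be the open set on which $\tau$ lies in the image of the smooth locus of $\rho$. In characteristic zero this image is non-empty by Lemma \ref{lem:secant}. It is stable under adding diagonal matrices, and $\Gamma$ dominates $K_0$. So the fibres of $U$ over $B_\QQ$ are non-empty.

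For large $p$, apply Theorem \ref{thm:hr} to a superspecial choice of the $C_v$. We obtain a point $(\tau_0,\F)\in\Gamma^\circ(k)$ satisfying \eqref{eq:frob}, and a point $x\in S(k)$ over $\tau_0$ at which $\rho$ is smooth. By Lemma \ref{lem:flag}, the functions $\bar h_{ab}$ vanish at $\tau_0$ for all $(a,b)\in D$ and for no corner.

Let $Z$ be the common zero locus of the $\bar h_{ab}$, $(a,b)\in D$, in a neighbourhood of $\tau_0$ in $K_k$. By Lemma \ref{lem:flag}, the flag of the vectors $y_j$ lifts the perfection of $Z$, near $\tau_0$, to the subscheme $\{\pi_1=\Fr_p\circ\,\pi_2\}$ of $\Gamma^\circ_k$. The tangent spaces of this subscheme are the kernels of $d\pi_1$, so it has dimension at most $e$. Thus $Z$ has codimension at least $c$ at $\tau_0$.

Now take $\O$ and $\tau$ from Proposition \ref{prop:periods}, and $h_{ab}\in\O$ from Proposition \ref{prop:leading}. The $h_{ab}$ are units for the corners, and they lie in the maximal ideal for $(a,b)\in D$. Let $Y\subset\Spec\O$ be the zero locus of these $c$ elements. Every component of $Y$ has codimension at most $c$. On the other hand, $Y\cap\{\eps=0\}$ is the preimage of $Z$ under the flat map $\Spec\O/\eps\to K_k$, so it has codimension at least $c+1$ in $\Spec\O$. Hence every component of $Y$ has codimension exactly $c$ and is not contained in $\{\eps=0\}$.

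By Propositions \ref{prop:schur} and \ref{prop:periods}, the set $Y\setminus\{\eps=0\}$ is the preimage of $\M_g[\ge\xi]$, and all its points have Newton polygon $\xi$. The map to $\M_{g,k}$ is flat. It therefore sends a generic point of $Y$ to the generic point of a component of $\M_g[\ge\xi]$ of codimension $c$. A general closed point of that component is the required curve.
\end{proof}

\appendix

\section{The choice of the graph}\label{app}

We prove Proposition \ref{prop:graph}. Put $c=c(\zeta)$, and note that $c\le(m+1)^2/4$.

\subsection{Two criteria}

Profiles are obtained by a device familiar from rank-metric codes (cf.\ \cite{Ro}).

\begin{lem}\label{lem:band}
Let $K\subset\Sym_m$ be closed and stable under scalars. Let $\lambda_i$ be the largest number of non-zero entries on the $i$-th superdiagonal of a matrix in $K$ which vanishes above that superdiagonal. Then \eqref{eq:profile} holds.
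\end{lem}
\begin{proof}
Let $K^i\subset K_{\le r}$ be the cone of matrices vanishing above the $i$-th superdiagonal. The non-zero entries on this superdiagonal form the diagonal of a triangular submatrix, so there are at most $\min(\lambda_i,r)$ of them. The projection of $K^i$ to this superdiagonal thus has image of dimension at most $\min(\lambda_i,r)$, and its fibre over $0$ is $K^{i-1}$. Every component of $K^i$ contains $0$, so $\dim K^i\le\dim K^{i-1}+\min(\lambda_i,r)$.
\end{proof}

Order the vertices of a gluing graph so that adjacent vertices of genus $2$ are consecutive. Then $\lambda_i$ is the number of permitted entries on the $i$-th superdiagonal, with one correction: a $2\times2$ block of rank at most one contributes only $1$ to $\lambda_2$, because its two entries there have product zero once its upper right entry vanishes. In particular, $\sum\lambda_i=\dim K(\G)$.

To test \eqref{eq:adapted}, we set
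\[
\mu_i=m-\lambda_i,\qquad \Delta_j=\mu_0+\dots+\mu_{j-1}.
\]
Extend $\zeta|_{[0,m]}$ to $[0,\infty)$ with slope $1/2$. Let $X_b$ be the largest integer with $\zeta(X_b)\le b$, and put $\Xi_j=X_0+\dots+X_{j-1}$. Then $\beta_b=(m-X_b)^+$. We have $X_b\ge2b$, and convexity gives $X_b\ge\lfloor bX_j/j\rfloor$ for $b\le j$, so that $X_b+X_{j-b}\ge X_j-1$. Therefore
\begin{equation}\label{eq:Xi}
\Xi_j\ge j(j-1),\qquad 2\,\Xi_j\ge(j-1)(X_j-1).
\end{equation}

\begin{lem}\label{lem:test}
Suppose that $\sum\lambda_i>c$ and that $\lambda_i=0$ for $i\ge w$. If \eqref{eq:adapted} fails, then there is a largest $j\ge2$ with $\Xi_j\le\Delta_j$. It satisfies $3\le j<w$ and violates the inequality
\begin{equation}\label{eq:test}
\Delta_j<\max\big\{j(j-1),\ \tfrac12(j-1)\mu_j\big\}.
\end{equation}
\end{lem}
\begin{proof}
Condition \eqref{eq:adapted} holds for $j=2$ by \eqref{eq:rows}. At the first $j$ for which it fails, we therefore have $\beta_{j-1}>0$, and the failure says $\Xi_j\le\Delta_j$. For $j\ge w$ we have $\Xi_j\ge jm-c>\Delta_j$. Thus the largest $j$ with $\Xi_j\le\Delta_j$ lies in $[3,w)$, and it satisfies $X_j\ge\mu_j+1$. Now apply \eqref{eq:Xi}.
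\end{proof}

All graphs below have $b_1=f'$, so that $\sum\lambda_i>c$ by \eqref{eq:dimK}.

\subsection{Trees: $f'=0$}

Take a chain of $n+1$ vertices of genus $2$, and attach leaves of genus $1$ as follows. If $m$ is even, attach one at each end, so that $m=2n+4$. If $m\in\{3,5,7\}$, attach one at one end, so that $n\le2$. If $m\ge9$ is odd, attach one at each end and a third one at the second vertex of the chain, so that $m=2n+5$ and $n\ge2$. We claim that
\[
\lambda=(m,\ m-1,\ m-2-n,\ n)
\]
is a profile. Granting this, \eqref{eq:test} for $j=3$ reads $n+3<\max\{6,m-n\}$, which holds in all three cases.

In the first two cases the claim is Lemma \ref{lem:band}. In the third, write a matrix as $(\tau^-,d,u)$. Here $\tau^-$ lies in the cone $K^-$ of the graph without the third leaf, $d$ is the diagonal entry of that leaf, and $u$ is its $1\times2$ block. The cone $K^-$ has profile $(m-1,m-2,m-3-n,n)$. Put $\Phi=\sum\min(\lambda_i,r)$, and consider the matrices of rank at most $r$.
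\begin{itemize}
\item Those with $d=0$ and $u=0$ have dimension $\dim K^-_{\le r}\le\Phi$.
\item If $d\ne0$, then $\tau^--u^tu/d\in K^-_{\le r-1}$. This gives dimension at most $3+\dim K^-_{\le r-1}\le\Phi$.
\item If $d=0$ and $u\ne0$, then the restriction of $\tau^-$ to $\ker u$ has rank at most $r-2$. The restriction has the same shape as $\tau^-$, except that the second vertex of the chain now has size $1$. Suppose that exactly $i$ of the two off-diagonal blocks at this vertex vanish. Lemma \ref{lem:band} then applies to the restriction with $\lambda'=(m-2,\,m-3-i,\,m-3-n-i,\,n-2)$. There are $2$ parameters for $u$, and $4+i$ for $\tau^-$ with given restriction. The dimension is at most
\[
6+i+\sum_{l=0}^3\min(\lambda'_l,r-2)=i-2+\sum_{l=0}^3\min(\lambda'_l+2,r).
\]
The last sum is at most $\Phi+1$ for $i=0$, and at most $\Phi$ for $i=1,2$. So the dimension is at most $\Phi$.
\end{itemize}

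\subsection{Chains: $1\le f'\le(2m-7)/3$}\label{app:chains}

Write $f'=2M-1+\eta$ with $M\ge1$ and $\eta\in\{0,1\}$. Define $s$ by $m=3M+2\eta+2+s$. Then
\begin{equation}\label{eq:s}
2s+\eta=2m-7-3f',
\end{equation}
so $s\ge0$. Put $n=\lfloor s/2\rfloor$. Take the chain consisting, in this order, of $\eta$ vertices of genus $2$, then $M$ of genus $3$, then $n+1$ of genus $2$, and finally a leaf if $s$ is odd. It has $b_1=f'$, and Lemma \ref{lem:band} gives
\[
\lambda=(m,\ m-1,\ m-2-n,\ m-3-s+n,\ f',\ M-1).
\]
Thus $\Delta_3=n+3$, $\Delta_4=s+6$ and $\Delta_5=2s+M+\eta+9$, while $\mu_4=s+M+\eta+3$ and $\mu_5=s+2M+2\eta+3$.

Suppose that \eqref{eq:adapted} fails, and let $j$ be as in Lemma \ref{lem:test}. The value $j=5$ requires $M\ge2$, but then $\Delta_5<2\mu_5$. For $j=4$ we have $s+6<\max\{12,\frac32(s+4)\}$. Hence $j=3$, so that $\Xi_3\le n+3$ and $\Xi_5>\Delta_5\ge4n+10$. Applying \eqref{eq:Xi} twice gives $\Xi_4\le2n+7$ and $\Xi_5\le\frac53(2n+7)+1$. This forces $n\le2$, which contradicts $\Xi_3\ge6$.

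\subsection{Bands: $f'\ge1$ and $f'>(2m-7)/3$}

Put $f_1=\lfloor(2m-7)/3\rfloor$. The minimality of $f'$ gives $c\ge3m-3$ and $c\ge5m-12$, so $m\ge15$. Write
\[
f'=f_0+2+3l,\qquad f_1-2\le f_0\le f_1,\qquad l\ge0 .
\]
Start with the chain of \S\ref{app:chains} for $f_0$, with its parameters $M,\eta,s,n$, and put $q=m-3M=s+2\eta+2$. By \eqref{eq:s} we have $2s+\eta\le8$, so
\[
s+\eta\le4,\qquad q\le7,\qquad M\ge3 .
\]
If $l=0$, then $f_0\ge f_1-1$ and $s\le2$.

Join the first vertex after those of genus $3$ to the second last vertex of genus $3$. Then join $l$ further pairs of vertices of genus $3$, in order of increasing distance along the chain. The resulting graph has $b_1=f'$. There are enough pairs, by the minimality of $f'$: using all of them would give a cone of dimension at least
\[
\binom{m-q+1}{2}+3q+9\ \ge\ \frac{(m-6)(m-7)}2+30\ >\ \frac{(m+1)^2}4 .
\]

The first added block contributes $1,2,2,1$ to $\lambda_4,\dots,\lambda_7$. A pair at distance $d$ contributes $1,2,3,2,1$ to $\lambda_{3d-2},\dots,\lambda_{3d+2}$. Let $d\ge2$ be the largest distance used, and let $u$ be the number of pairs at that distance; for $l=0$ we put $d=2$ and $u=0$. Set $z=M-d+1-u\ge1$. We verify \eqref{eq:test} for all $j$ in the range of Lemma \ref{lem:test}. It holds for $j=3,4$, since $\Delta_3\le5$ and $\Delta_4\le10$.

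\medskip\noindent\emph{The case $d=2$.} The remaining values are
\[
\begin{array}{c|l|l|l}
j&\mu_j&\Delta_j&(j-1)\mu_j-2\Delta_j\\\hline
5&s+2\eta+3+2z&2s+\eta+9+z&6(z-1)+6\eta\\
6&s+2\eta+3+3z&3s+3\eta+12+3z&9(z-1)+4\eta-s\\
7&s+2\eta+4+3z+u&4s+5\eta+15+6z&6(z-1)+6u+2\eta-2s\\
8&s+2\eta+5+3z+2u&5s+7\eta+19+9z+u&3(z-1)+12u-3s
\end{array}
\]
The last row is needed only if $u\ge1$, since $\lambda_8=u$. If $z\ge2$, the last column is positive; for $u=0$ this uses $s\le2$. If $z=1$, then $u\ge1$ and
\begin{equation}\label{eq:full}
\Delta_5\le18,\qquad\Delta_6\le27,\qquad\Delta_7=4s+5\eta+21\le38,
\end{equation}
so $\Delta_j<j(j-1)$ for $j\le7$. For $j=8$, the last column is positive if $u\ge2$, and $\Delta_8\le51<56$ if $u=1$.

\medskip\noindent\emph{The case $d\ge3$.} Put
\[
J=3d,\qquad \alpha=q+3-J\le1,\qquad \nu_i=\mu_i-2i,\qquad E_j=\sum_{i<j}\nu_i=\Delta_j-j(j-1).
\]
Then \eqref{eq:test} holds as soon as $E_j<\kappa\nu_j$ for some $0\le\kappa\le(j-1)/2$. The values \eqref{eq:full} are unchanged, and $\nu_i\le q-i$ for $7\le i\le J-3$. Hence $E_j<0$ for $3\le j\le J-2$. Moreover,
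\[
E_{J-2}\le\alpha-5 .
\]
For $J=9$ this follows from \eqref{eq:full} and $s+\eta\le4$. For $J\ge12$ it follows from $E_9\le-5$ and $\nu_{J-3}\le\alpha$.

The last five diagonals give
\[
\nu_{J-2}\le\alpha+(z-2),\qquad \nu_{J-1}=\alpha+2(z-2),\qquad \nu_{J+i}=\alpha+3(z-2)+i(u-2)\quad(i=0,1,2).
\]
Since $u\ge1$ and $\alpha\le1$, we obtain
\[
E_{J-1}<\tfrac12\nu_{J-1},\qquad E_J\le2\alpha-5+\nu_J<\nu_J,\qquad E_{J+1}\le2\nu_J-3<2\nu_{J+1}.
\]
Finally, $E_{J+2}\le2\alpha-5+2\nu_J+\nu_{J+1}$. If $z\ge3$, then $\alpha\le\nu_J-3$, so $E_{J+2}\le5\nu_{J+2}-2$; here $5\le(J+1)/2$. If $z\le2$, then $\nu_J\le1$ and $\nu_{J+1}=(\nu_J+\nu_{J+2})/2$, so $E_{J+2}<\frac12\nu_{J+2}$. This completes the proof of Proposition \ref{prop:graph}. \qed

\end{document}
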